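\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbf G}\newcommand{\PP}{\mathbf P}\newcommand{\M}{\mathbf M}\newcommand{\N}{\mathbf N}
\newcommand{\V}{\mathbf V}\newcommand{\U}{\mathbf U}
\newcommand{\J}{\mathfrak J}\newcommand{\C}{\mathfrak C}\newcommand{\T}{\mathfrak T}
\newcommand{\F}{\mathcal F}\newcommand{\HH}{\mathcal H}\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}\newcommand{\Sch}{\mathcal S}
\newcommand{\ns}{\mathrm{ns}}\newcommand{\ord}{\operatorname{ord}}\newcommand{\Ad}{\mathrm{Ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
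\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Period of the Ikeda type lift]{Period of the Ikeda type lift for $E_7$ over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katsurada, Kim and Yamauchi expressed the Petersson norm of the Ikeda type lift to $E_{7,3}$ of a level one elliptic eigenform through three values of the symmetric square $L$-function. We prove such a formula, with its exact constant, for every cuspidal representation of $GL_2$ over any number field and for the group of type $E_7$ attached to any exceptional Jordan algebra. It covers all square-integrable forms with the Hecke eigenvalues of the lift, cuspidal or not. For primitive forms of arbitrary weight, level and character we evaluate all the local factors.
\end{abstract}
\maketitle

\section{Introduction}

A lift of a modular form is normalized by its Fourier coefficients, and one would like to know its period, that is, its Petersson norm. The algebraicity of the normalized period is due to Furusawa \cite{Fu} for the Saito--Kurokawa lift, and to Choie and Kohnen \cite{CK} for the Duke--Imamoglu--Ikeda lift. Katsurada and Kawamura \cite{KK} proved an exact formula for the latter, and Katsurada \cite{Kat} treated the Hermitian lift. Higashitani \cite{Hi} recently obtained a formula for Hermitian lifts of Hilbert modular forms of full level.

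For the exceptional group $E_{7,3}$ over $\Q$, Kim and Yamauchi constructed a lift of elliptic eigenforms of level one \cite{KY1}, and later of newforms of weight at least two with no supercuspidal component \cite{KY2}. In level one, Katsurada, Kim and Yamauchi \cite{KKY} showed that the period is an explicit multiple of $\prod_{i=1}^3L(4i-3,\mathrm{Sym}^2\pi_f)$. Here we remove the restrictions on the level, the character, the archimedean type, the base field and the Jordan algebra.

Let $F$ be a number field, and $\psi$ a non-trivial character of $F\backslash\A$. Let $\C$ be an octonion algebra over $F$, and $\J$ the Jordan algebra of Hermitian matrices of size three over $\C$. Let $\G$ be the associated simply connected group of type $E_7$, with Siegel parabolic subgroup $\PP=\M\N$. Let $\pi$ be any cuspidal representation of $GL_2(\A)$ with unitary central character $\omega_\pi$. The Hecke characters $\chi$ with $\pi\otimes\chi\simeq\pi$ form a group $\mathcal X(\pi)$ of order $1$, $2$ or $4$.

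Fix a finite set $S$ of places containing the archimedean ones, at least one finite place, and the places where $\pi$ or $\psi$ ramifies. We take $S$ so large that the $S$-units have all possible signs at the real places. For $v\notin S$, let $\alpha_v,\beta_v$ be the Satake parameters of $\pi_v$, and put
\[
W_v^0(T)=\beta_v^{\ord_v\det T}f_T^v(\alpha_v/\beta_v)\quad(T\in\J(\OO_v),\ \det T\ne0),
\]
and $W^0_v(T)=0$ for $T\notin\J(\OO_v)$. Here $f^v_T$ is the polynomial attached to the Siegel series (Section 5). For a function $W$ on $\J(F_S)^\ns$, put $W_\A=W\otimes\bigotimes_{v\notin S}W_v^0$. In the notation of Section 2, $\PP$ acts on such functions, locally and globally, by
\begin{equation}\label{action}
(n(X)W)(T)=\psi((T,X))W(T),\qquad (mW)(T)=\omega_\pi(\nu(m))^{-1}|\nu(m)|^9W(m^tT).
\end{equation}
Put $K^S=\prod_{v\notin S}\G(\OO_v)$. Let $\HH_\pi$ be the subspace of $L^2(\G(F)\backslash\G(\A)/K^S)$ on which, for each $v\notin S$, the spherical Hecke algebra acts as it does on the degenerate principal series with parameter $\alpha_v/\beta_v$. These are the Hecke eigenvalues of the Ikeda type lift. Periods are taken with respect to the Tamagawa measure, which has total volume one. Put
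\[
\mathcal L^S(\pi)=\prod_{i=1}^3\frac{L^S(4i-3,\pi,\Ad)}{\zeta_F^S(4i+6)}.
\]

\begin{theorem}\label{main}
\begin{itemize}
\item[(1)] For $W\in C_c^\infty(\J(F_S)^\ns)$ there is a unique continuous function $\F_W$ on $\G(F)\backslash\G(\A)/K^S$ such that
\begin{equation}\label{expansion}
\F_W(p)=\sum_{T\in\J(F)^\ns}(pW_\A)(T)\qquad(p\in\PP(\A)).
\end{equation}
It belongs to $\HH_\pi$, and
\begin{equation}\label{period}
\langle\F_W,\F_W\rangle=\mathcal L^S(\pi)\sum_{\chi\in\mathcal X(\pi)}\int_{\J(F_S)}|W(T)|^2\chi_S(\det T)\,dT.
\end{equation}
\item[(2)] The continuous extension of $W\mapsto\F_W$ maps $L^2(\J(F_S))$ onto $\HH_\pi$. Thus \eqref{period} gives the period of every element of $\HH_\pi$.
\end{itemize}
\end{theorem}

The result can be stated without reference to a lifting. It then becomes an analogue, for these non-tempered representations, of the conjecture of Lapid and Mao \cite{LM}; see \cite{BZSV} for a general conjectural framework. Write $\F^{(T)}(g)=\int_{\J(F)\backslash\J(\A)}\F(n(X)g)\psi(-(T,X))\,dX$.

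\begin{corollary}\label{LM}
Let $\F\in\HH_\pi$ be a smooth vector. Let $T\in\J(F)$ be integral with unit determinant at all $v\notin S$. Then
\[
|\F^{(T)}(1)|^2=\frac1{\#\mathcal X(\pi)\,\mathcal L^S(\pi)}\int_{\J(F_S)}\langle n(X)\F,\F\rangle\,\psi(-(T,X))\,dX .
\]
The integral is a Fourier transform of distributions, and is a continuous function on $\J(F_S)^\ns$.
\end{corollary}

Now let $F=\Q$, and let $\C$ be the Cayley numbers, so that $\G(\R)$ acts on the exceptional domain $\T$. Let $\Gamma_0(N)\subset\G(\Z)$ be the inverse image of $\PP(\Z/N\Z)$. Let $f$ be a primitive form of weight $\kappa\ge1$, level $N$ and character $\varepsilon$, with Fourier coefficients $a_f(n)$. For $p\nmid N$ we have $a_f(p)=p^{(\kappa-1)/2}(\alpha_p+\beta_p)$ and $\alpha_p\beta_p=\varepsilon(p)$. Writing $e_p=\ord_p\det T$, put
\[
\F_f(Z)=\sum_{T\in\J(\Z)_{>0}}\ \prod_{p\mid N}a_f(p^{e_p})\prod_{p\nmid N}p^{(\kappa-1)e_p/2}W_p^0(T)\ \mathbf e((T,Z)).
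\]
For $N=1$ this is the lift of \cite{KY1}. Its period is $\int_{\Gamma_0(N)\backslash\T}|\F_f|^2\det(Y)^{\kappa+8}d^*Z$, with $d^*Z$ normalized as in the computations of \cite{KKY} (see Section 9).

\begin{theorem}\label{classical}
The series $\F_f$ is a square-integrable holomorphic modular form of weight $\kappa+8$ and character $\varepsilon^{-1}\circ\nu$ for $\Gamma_0(N)$. We have
\[
\langle\F_f,\F_f\rangle=\gamma(\kappa)\,\pi^{-3\kappa-27}N^{27}\prod_{i=1}^3D(4i-3,f),
\]
where
\[
D(s,f)=\prod_{p\nmid N}L_p(s,\pi_f,\Ad)\prod_{p\mid N}\bigl(1-|a_f(p)|^2p^{1-\kappa-s}\bigr)^{-1},\quad
\gamma(\kappa)=\frac{691\,(\kappa+7)!\,(\kappa+3)!\,(\kappa-1)!}{2^{6\kappa+40}\cdot3^3\cdot5\cdot7\cdot13}.
\]
\end{theorem}

The case $N=1$ is the main theorem of \cite{KKY}, except for a factor $14$ in the rational constant, which is explained in Remark \ref{fourteen}. By Sturm \cite{St}, $D(r,f)/(\pi^{\kappa+2r-1}\langle f,f\rangle)$ is algebraic for odd $r$ with $1\le r\le\kappa-1$. This gives

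\begin{corollary}
If $\kappa\ge10$, then $\langle\F_f,\F_f\rangle/\langle f,f\rangle^3$ is algebraic.
\end{corollary}

In \cite{KKY} the period is the residue of a Rankin--Selberg integral, which becomes an Euler product by the mass formula for $F_4$. We retain the use of the mass formula. However, our forms are not known in advance to be cuspidal or even square-integrable, so we cannot integrate them against an Eisenstein series. We use mixing instead, as in Eskin and McMullen \cite{EM}, together with a non-divergence theorem of Gorodnik and Oh \cite{GO}. The unramified factors come from Plancherel's theorem, and no explicit formula for the Siegel series is needed.

The lifts of \cite{KY2} do not suffice for Theorem \ref{main}, so we include a construction. Its local part follows Ikeda \cite{Ik}, Ikeda and Yamana \cite{IY}, and \cite{KY2}. The ramified places are handled by weak approximation, in the manner of the converse theorem \cite{CPS}.

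Section 2 describes the group, and Section 3 the mass formula. Sections 4 and 5 contain the local theory, and Section 6 the construction of the lift. We prove the two parts of Theorem \ref{main} in Sections 7 and 8, and Theorem \ref{classical} in Section 9.

\smallskip
\noindent\textbf{Notation.} We put $F_S=\prod_{v\in S}F_v$ and $F_\infty=F\otimes\R$, and $\A^S$ denotes the adeles away from $S$. The set of finite places in $S$ is $\Sigma$. The superscript ``ns'' means that the determinant is invertible. Vector spaces carry self-dual measures unless stated otherwise. For a semisimple or unipotent group $H$, we give $[H]=H(F)\backslash H(\A)$ volume one. Groups act on automorphic forms by right translation. The symbol $\prod_r$ denotes the product over $r=1,5,9$, and $\mathbf e(x)=\exp(2\pi\sqrt{-1}x)$.

\section{Exceptional Jordan algebras and the group of type $E_7$}

By a theorem of Albert, every exceptional Jordan algebra over $F$ is reduced. It is therefore isotopic to one of our algebras $\J$, and gives the same group. We fix a maximal order $\mathfrak o$ of $\C$. It defines the lattices $\J(\OO_v)$, which are unimodular for the trace form $(X,Y)$, and the hyperspecial subgroups $\G(\OO_v)$. We refer to \cite{Ba} and \cite[Sections 3, 4]{KY1} for the following formulas, which hold for any $\C$.

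We have $\N=\{n(X)\mid X\in\J\}$ and $mn(X)m^{-1}=n(mX)$ for $m\in\M$. We denote by $m^t$ the adjoint of $m$ for the trace form. The character group of $\M$ has a generator $\nu$ with $\det(mX)=\nu(m)^2\det X$, and the modulus character of $\PP$ is $|\nu|^{18}$. The group $\M'=\ker\nu$ is simply connected of type $E_6$.

The three diagonal entries of $\J$ give three commuting copies of $SL_2$ in $\G$. Let $w_i$ and $t_i(a)$ be the images of $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\mathrm{diag}(a,a^{-1})$ in the $i$-th copy. Then $t_i(a)$ multiplies the $i$-th row and column by $a$, and $\nu(t_i(a))=a$. Put $w=w_1w_2w_3$ and $\N^-=w\N w^{-1}$. \emph{We identify $SL_2$ with the third copy.} The group $\G(F_v)$ is generated by $\PP(F_v)$ and $SL_2(F_v)$.

Write an element of $\J$ in blocks as $(B,x,c)$, with $B$ in the space $\J_2$ of Hermitian matrices of size two, $x\in\C^2$ and $c\in F$. The trace form is then
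\[
((B,x,c),(Y,z,b))=(B,Y)+\langle x,z\rangle+cb.
\]
Put $B[\xi]=\frac12\langle B\xi,\xi\rangle$. There is a vector subgroup $\{u(\xi)\mid\xi\in\C^2\}$ of $\M'$ with
\[
u(\xi)^t(B,x,c)=(B,\ x+B\xi,\ c+\langle x,\xi\rangle+B[\xi]).
\]
If $\det B$ is invertible, then $T=(B,x,c)$ is uniquely of the form $u(\xi)^t(B\bot y)$, and
\begin{equation}\label{coord}
\det T=y\det B,\qquad dT=|\det B|^8\,dB\,d\xi\,dy .
\end{equation}

The elements $n(Y,z,0)u(\xi)$ form a two-step nilpotent group $\V$ with centre $\{n(Y,0,0)\}$. The group $SL_2$ centralizes this centre, and acts on the quotient as on sixteen copies of its standard representation. For $B\in\J_2^\ns$, the quadratic form $B[\xi]$ has dimension $16$ and trivial discriminant. Hence we have the unitary Weil representation $\omega_B$ of $SL_2\ltimes\V$ on the Schwartz space $\Sch(\C^2)$, locally and globally:
\begin{gather*}
\omega_B(u(\xi'))\Phi(\xi)=\Phi(\xi+\xi'),\qquad \omega_B(t_3(a))\Phi(\xi)=|a|^8\Phi(a\xi),\\
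\omega_B(n(X))\Phi(\xi)=\psi\bigl((u(\xi)^t(B\bot0),X)\bigr)\Phi(\xi),
\end{gather*}
and $\omega_B(w_3)$ is a multiple of the Fourier transform for $B[\xi]$. For a function $W$ on $\J^\ns$ we put
\[
W[B](\xi,y)=W(u(\xi)^t(B\bot y)),\qquad [W,\Phi]_B(y)=\int_{\C^2}W[B](\xi,y)\overline{\Phi(\xi)}\,d\xi .
\]
Under \eqref{action}, $\V$ acts on $W[B]$ by $\omega_B$ in the variable $\xi$.

\section{Mass formula and non-divergence for the groups of type $F_4$}

For $T\in\J(F)^\ns$, the group $\U_T=\{m\in\M'\mid m^tT=T\}$ is of type $F_4$, and its centralizer in $\M'$ is finite. Let $\J_d$ be the variety $\det T=d$, with the gauge form $\omega_d=dT/d(\det T)$.

\begin{proposition}\label{mass}
\begin{itemize}
\item[(1)] For finite $v$ and $d\in F_v^\times$, the group $\M'(F_v)$ is transitive on $\J_d(F_v)$. For $d\in F^\times$, the map $\J_d(F)/\M'(F)\to\J_d(F_\infty)/\M'(F_\infty)$ is bijective.
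\item[(2)] For $d\in F^\times$ and a measurable function $\Psi\ge0$ on $\J_d(\A)$,
\[
\int_{[\M']}\sum_{T\in\J_d(F)}\Psi(m^tT)\,dm=\int_{\J_d(\A)}\Psi\,|\omega_d|.
\]
\item[(3)] For $\epsilon>0$ there is a compact set $\Omega\subset[\M']$ of volume at least $1-\epsilon$ with the following property. For all $d$ and $\Psi$, the part of the integral in \textup{(2)} over $\Omega$ is at least $1-\epsilon$ times the whole.
\end{itemize}
\end{proposition}

\begin{proof}
Since $\M'$ and $\U_T$ are simply connected, (1) follows from the vanishing of $H^1$ at finite places and the Hasse principle \cite[Theorems 6.4, 6.6]{PR}. Both groups have Tamagawa number one \cite{Ma}. The integral over a measurable set $\Omega\subset[\M']$ therefore unfolds to
\[
\sum_{T\in\J_d(F)/\M'(F)}\int_{\U_T(\A)\backslash\M'(\A)}\Psi(m^tT)\,\mu_{T,m}(\Omega)\,dm,
\]
where $\mu_{T,m}$ is the probability measure on the orbit $[\U_T]m\subset[\M']$. Taking $\Omega=[\M']$ and using (1), we obtain (2).

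Consider a sequence of connected semisimple $F$-subgroups of a simply connected group. Suppose that their centralizers are anisotropic, and that at one common place none of them has a compact factor. By \cite[Theorem 1.7(1)]{GO}, any sequence of translates of the adelic orbits of their simply connected covers is then tight. This applies to any sequence $\mu_{T_i,m_i}$, because $\U_{T_i}$ splits at every finite place. Hence the whole family $\{\mu_{T,m}\}$ is tight, which proves (3).
\end{proof}

\section{Local Fourier--Jacobi coefficients}

Let $\K(\pi_v)$ be the Kirillov model of $\pi_v$, normalized to consist of the functions $|y|^{-1/2}\mathcal W(\mathrm{diag}(y,1))$ with $\mathcal W$ a smooth Whittaker function. The form $\int|k(y)|^2dy$ is finite and invariant. If $\pi_v\otimes\chi\simeq\pi_v$, then multiplication by $\chi$ preserves $\K(\pi_v)$ and commutes with $SL_2(F_v)$.

In this section $v$ is a finite place where $\pi_v$ is unramified, or the symbol $\infty$. Write $\pi_v$ as a \emph{quotient} of a principal series $\mathrm{Ind}(\mu_1,\mu_2)$, and put $\mu=\mu_1\mu_2^{-1}$. The quotient map sends a section $\tilde h$ to the analytic continuation of
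\begin{equation}\label{kirillov}
\mu_2(y)\int_{F_v}\tilde h(w_3n(0,0,b))\psi(-by)\,db\ \in\K(\pi_v).
\end{equation}
Let $I(\mu)$ be the space of smooth functions $h$ on $\G(F_v)$ with $h(pg)=\mu(\nu(p))|\nu(p)|^9h(g)$. For $T\in\J(F_v)^\ns$ put
\[
\lambda_T(h)=\int_{\J(F_v)}h(wn(X))\psi(-(T,X))\,dX,\qquad W_h(T)=\mu_2(\det T)\lambda_T(h).
\]
By Karel \cite{Kar2} and Wallach \cite{Wa}, $\lambda_T$ extends holomorphically to all $\mu$ as a continuous functional. For finite $v$ it spans the space of functionals on $I(\mu)$ on which $n(X)$ acts by $\psi((T,X))$. The continuation also holds for the Jacquet integral over $\J_2$ on the subgroup of type $D_6$ generated by the $n(Y,0,0)$ and $w_1w_2$.

By analytic continuation, $T\mapsto\lambda_T(h)$ is the restriction to $\J(F_v)^\ns$ of the Fourier transform of the distribution $h(wn(X))$. Likewise, $h\mapsto W_h$ is equivariant for the action \eqref{action}. Every element of $C_c^\infty(\J(F_v)^\ns)$ is of the form $W_h$, since a Schwartz function on $w\N(F_v)$ extends by zero to a smooth section.

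\begin{lemma}\label{growth}
Let $v=\infty$. There is $A>0$ such that, for every $A'$,
\[
|W_h(T)|\le c(h)\,(1+\|(\det T)^{-1}\|)^A(1+\|T\|)^{-A'},
\]
where $c$ is a continuous seminorm depending on $A'$.
\end{lemma}

\begin{proof}
Gaussian elimination with pivots of maximal size diagonalizes $T$ by an element of a fixed compact subset of $\M(F_\infty)$. Hence $T=m^tT_0$, where $T_0$ lies in a finite set and the norm of $m$ is polynomially bounded in $\|T\|$ and $\|(\det T)^{-1}\|$. The continuity of $\lambda_{T_0}$ and the moderate growth of $I(\mu)$ give a polynomial bound for $W_h$. Apply this bound to the derivatives of $h$ along $\N$, which multiply $W_h$ by arbitrary polynomials.
\end{proof}

The next proposition is Ikeda's computation \cite{Ik}; see also \cite[Section 7]{KY2}.

\begin{proposition}\label{FJ}
Let $h\in I(\mu)$, $B\in\J_2(F_v)^\ns$ and $\Phi\in\Sch(\C^2(F_v))$. Then $[W_h,\Phi]_B\in\K(\pi_v)$, and
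\[
[W_{gh},\omega_B(g)\Phi]_B=\pi_v(g)[W_h,\Phi]_B\qquad(g\in SL_2(F_v)).
\]
\end{proposition}

\begin{proof}
Put $\V_0=\{n(0,z,0)\}$. The element $w_1w_2$ conjugates $\V_0$ into $\M'$, so for $\mathrm{Re}\,\mu\gg0$ we may define
\begin{align*}
\tilde h(g)&=\int_{\V_0\backslash\V}h(w_1w_2\eta g)\,\overline{\omega_B(\eta g)\Phi(0)}\,d\eta\\
&=\int_{\C^2}\Bigl(\int_{\J_2}h(w_1w_2n(Y,0,0)u(\xi)g)\psi(-(B,Y))\,dY\Bigr)\overline{\omega_B(g)\Phi(\xi)}\,d\xi .
\end{align*}
The inner integral is a Jacquet integral for $D_6$. It is entire in $\mu$ and grows polynomially in $\xi$, locally uniformly in $\mu$. So $\tilde h$ is defined for all $\mu$, and it is equivariant in the pair $(h,\Phi)$.

The first expression shows that $\tilde h$ is left invariant under $n(0,0,b)$. Since $u(\xi)t_3(a)=t_3(a)u(a\xi)$, we have $\tilde h(t_3(a)g)=\mu(a)|a|^{9+8-16}\tilde h(g)$. Thus $\tilde h$ is the restriction to $SL_2$ of a unique section of $\mathrm{Ind}(\mu_1,\mu_2)$.

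Now $w_3$ conjugates $\{u(\xi)\}$ onto $\V_0$. Write $X=(Y,z,b)$. For $\mathrm{Re}\,\mu\gg0$, the integral in \eqref{kirillov} is therefore a non-zero multiple of
\[
\int_\J h(wn(X))\,\overline{\omega_B(w_3n(X))\Phi(0)}\,\psi(-by)\,dX
=c_B\int_{\C^2}\lambda_{u(\xi)^t(B\bot y)}(h)\,\overline{\Phi(\xi)}\,d\xi ,
\]
where $c_B\neq0$ depends only on $B$. This identity continues to all $\mu$. By \eqref{coord}, $[W_h,\Phi]_B$ is a fixed multiple of the image of $\tilde h$ in $\K(\pi_v)$.
\end{proof}

\begin{corollary}\label{unitary}
Suppose that $W_h$ is square-integrable. Then so is $W_{gh}$ for every $g\in\G(F_v)$. If $\pi_v\otimes\chi\simeq\pi_v$, then $\int|W_{gh}(T)|^2\chi(\det T)\,dT$ is independent of $g$.
\end{corollary}

\begin{proof}
For $g\in\PP(F_v)$ this follows from \eqref{action}. Choose an orthonormal basis $\{\Phi_i\}$ of $L^2(\C^2(F_v))$ spanning a dense subspace of the Schwartz space. By \eqref{coord}, the integral for $h$ is
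\[
\int_{\J_2}|\det B|^8\chi(\det B)\sum_i\int\bigl|[W_h,\Phi_i]_B(y)\bigr|^2\chi(y)\,dy\,dB .
\]
For $g\in SL_2(F_v)$, compute the integral for $gh$ with the basis $\{\omega_B(g)\Phi_i\}$. Proposition \ref{FJ} gives the assertion, first for $\chi=1$ and then in general. These two subgroups generate $\G(F_v)$.
\end{proof}

\section{Mean square of the Siegel series}

Let $v$ be a finite place where $\pi_v$ and $\psi_v$ are unramified, with residue field of order $q$ and prime element $\varpi$. Let $h_s\in I(|\cdot|^s)$ be the spherical vector with $h_s(1)=1$. Then
\begin{equation}\label{height}
h_s(wn(X))=\max(1,\|X\|,\|X\times X\|,|\det X|)^{-s-9}.
\end{equation}
The roots in $\N$ have heights $1,\dots,17$, then $5,\dots,13$, and $9$. The Gindikin--Karpelevich formula thus gives
\begin{equation}\label{GK}
c(s):=\int h_s(wn(X))\,dX=\prod_r\frac{\zeta_v(s+r-9)}{\zeta_v(s+r)}\qquad(\mathrm{Re}\,s>8).
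\end{equation}
We also use Igusa's formula (\cite[Chapter 10]{Ig2}; cf.\ \cite[Proposition 6.1]{KKY})
\begin{equation}\label{igusa}
Z(s):=\int_{\J(\OO_v)}|\det T|^s\,dT=\prod_r\frac{\zeta_v(s+r)}{\zeta_v(r)}.
\end{equation}
For $F_v=\Q_p$ the polynomial in the next lemma is that of Karel \cite{Kar1}.

\begin{lemma}\label{siegel}
We have $\lambda_T(h_s)=0$ unless $T\in\J(\OO_v)$, and in that case
\[
\lambda_T(h_s)=f^v_T(q^{-s})\prod_r\zeta_v(s+r)^{-1}.
\]
Here $f_T^v$ is a real polynomial of degree $e=\ord_v\det T$ with $f^v_T(0)=1$ and $\tau^ef^v_T(\tau^{-1})=f^v_T(\tau)$. Its coefficients are bounded by $q^{Ae}$, with an absolute constant $A$.
\end{lemma}

\begin{proof}
The function \eqref{height} is even and periodic under $\J(\OO_v)$, which gives the vanishing. For integral $T$, it shows that $\lambda_T(h_s)$ is a real power series in $\tau=q^{-s}$, with constant term $1$ and $l$-th coefficient bounded by $q^{27l}$. As $\lambda_T(h_s)$ is entire, $f_T^v$ is meromorphic in $\tau$, with poles at most at $q,q^5,q^9$.

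The similitude group of $\det$ is transitive on $\J(F_v)^\ns$. By the local functional equation \cite{Ig1}, the Fourier transform of $|\det X|^{s-9}$ is therefore $\gamma_v(s)|\det T|^{-s}$ for a meromorphic function $\gamma_v$. Testing on $\J(\OO_v)$ gives $\gamma_v(s)=Z(s-9)/Z(-s)$.

Let $M(s)h(g)=\int h(wn(X)g)\,dX$. The substitution $X\mapsto-X^{-1}$ gives
\[
M(s)h(wn(Y))=\int|\det X|^{s-9}h(wn(X+Y))\,dX .
\]
Hence $\lambda_T(M(s)h)=\gamma_v(s)|\det T|^{-s}\lambda_T(h)$ when $h$ is supported in the open cell. By uniqueness this holds for all $h$. Take $h=h_s$, so that $M(s)h_s=c(s)h_{-s}$. By \eqref{GK} and \eqref{igusa} we obtain the functional equation of $f^v_T$. It excludes the three poles and shows that $f_T^v$ is a polynomial of degree $e$. The bound on its coefficients follows.
\end{proof}

Take $\mu_1(\varpi)=\alpha_v$, $\mu_2(\varpi)=\beta_v$ and $q^{-s}=\alpha_v/\beta_v$. By Kim and Shahidi \cite{KS} we have $|\alpha_v|,|\beta_v|\le q^{1/9}$, so $|\mathrm{Re}\,s|\le2/9$. Put $h_v^0=h_s\prod_r\zeta_v(s+r)$. Then $W_{h_v^0}=W_v^0$. Let $\mathcal V_v$ be the $\G(F_v)$-span of $h_v^0$; it is also its $\PP(F_v)$-span. For $t\ge0$ and an unramified character $\chi$ with $\chi^2=1$, put
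\[
Z_v(t,\chi)=\int|W_v^0(T)|^2\chi(\det T)|\det T|^t\,dT.
\]

\begin{proposition}\label{unram}
\begin{itemize}
\item[(1)] $Z_v(0,1)=\prod_rL_v(r,\pi,\Ad)/\zeta_v(r+9)$.
\item[(2)] $\zeta_v(1)Z_v(t,\chi)=L_v(1+t,\pi\times\tilde\pi\otimes\chi)\,(1+O(q^{-14/9}))$, uniformly in $v$ and $t\geq0$.
\item[(3)] If $\alpha_v=-\beta_v$ and $\ord_v\det T$ is odd, then $W_h(T)=0$ for all $h\in\mathcal V_v$. In particular $Z_v(t,\chi)=Z_v(t,1)$ whenever $\pi_v\otimes\chi\simeq\pi_v$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) The value $W_v^0(T)$ is a real symmetric polynomial in $\alpha_v,\beta_v$, and $\{\bar\alpha_v,\bar\beta_v\}=\{\alpha_v^{-1},\beta_v^{-1}\}$. Hence $|W_v^0(T)|^2=f_T^v(q^{-s})f_T^v(q^s)$. We have $|h_{\pm s}|^2=h_{9\pm2\mathrm{Re}\,s}$ and $|\mathrm{Re}\,s|<1/2$. By \eqref{GK}, both functions $h_{\pm s}(wn(X))$ are square-integrable. Since $h_sh_{-s}=h_9$, Plancherel's theorem gives
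\[
Z_v(0,1)=\prod_r\zeta_v(r+s)\zeta_v(r-s)\int\lambda_T(h_s)\lambda_T(h_{-s})\,dT=c(9)\prod_r\zeta_v(r+s)\zeta_v(r-s),
\]
which is the asserted value.

(2) For integral $T$ with $\ord_v\det T=0$ or $1$, Lemma \ref{siegel} gives $W_v^0(T)=1$ or $\alpha_v+\beta_v$, respectively. By \eqref{igusa} these $T$ contribute
\[
1+\chi(\varpi)|\alpha_v+\beta_v|^2q^{-1-t}+O(q^{-4})
\]
to $\zeta_v(1)Z_v(t,\chi)$. This agrees with the $L$-factor up to $O(q^{-14/9})$. The contribution of the other $T$ is bounded by its value at $(t,\chi)=(0,1)$, which is $O(q^{-14/9})$ by (1).

(3) The functional equation gives $f^v_T(-1)=0$ for odd $e$, and $\M(F_v)$ preserves the parity of $e$.
\end{proof}

Suppose that $B$ is unimodular, and let $\Phi_v^0$ be the characteristic function of $\mathfrak o_v^2$. By Proposition \ref{FJ}, $[W_v^0,\Phi_v^0]_B$ is fixed by $SL_2(\OO_v)$, and its value at $1$ is $1$. The vectors of $\K(\pi_v)$ fixed by $SL_2(\OO_v)$ are the multiples of the normalized spherical vector $k_v^0$. Hence
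\begin{equation}\label{spherical}
[W_v^0,\Phi_v^0]_B=k_v^0 .
\end{equation}

\section{The Ikeda type lift}

\begin{definition}
Let $W_\Sigma$ be a function on $\J(F_\Sigma)^\ns$, and $h\in I(\mu_\infty)$. We call the pair $(W_\Sigma,h)$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] $W_\Sigma$ and $W_h$ are square-integrable. Moreover $W_\Sigma$ has bounded support, is $O(|\det T|_\Sigma^{-A})$ for some $A$, and is fixed by an open subgroup of $\PP(F_\Sigma)$.
\item[(b)] For every $B\in\J_2(F_\Sigma)^\ns$, the function $W_\Sigma[B]$ lies in $\Sch(\C^2(F_\Sigma))\otimes\K(\pi_\Sigma)$. It is fixed under $\omega_B\otimes\pi_\Sigma$ by an open subgroup of $SL_2(F_\Sigma)$ independent of $B$.
\item[(c)] $W_\Sigma(T)W_{gh}(T)=0$ for all $g\in\G(F_\infty)$ and all $T=(B,x,c)\in\J(F)^\ns$ with $\det B=0$.
\end{itemize}
For $g\in SL_2(F_\Sigma)$, we write $W'_\Sigma=gW_\Sigma$ if $W'_\Sigma[B]=(\omega_B\otimes\pi_\Sigma)(g)W_\Sigma[B]$ for all $B\in\J_2(F_\Sigma)^\ns$.
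\end{definition}

Let $\mathcal D$ be the space $C_c^\infty(\J_2(F_\Sigma)^\ns)\otimes\Sch(\C^2(F_\Sigma))\otimes\K(\pi_\Sigma)$ of functions of $(B,\xi,y)$, extended by zero to $\J(F_\Sigma)^\ns$. On the support of such a function, a small element of $\M(F_\Sigma)$ moves $B$ and $\xi$ slightly, and multiplies $y$ by a unit close to $1$. Also $\omega_B(g)\Phi$ is locally constant in $B$. Hence $\mathcal D$ is stable under $SL_2(F_\Sigma)$, and $(W_\Sigma,h)$ is admissible whenever $W_\Sigma\in\mathcal D$ and $W_h\in L^2$.

For an admissible pair put $\mathbf h=h\otimes\bigotimes_{v\notin S}h_v^0$, and
\[
\varphi(g;W_\Sigma)=\sum_{T\in\J(F)^\ns}W_\Sigma(T)W_{g\mathbf h}(T)\qquad(g\in\G(\A^\Sigma)).
\]
The sum runs over a lattice. On it, $\|(\det T)^{-1}\|$ and the product of the finite factors are polynomially bounded in $\|T\|$, by (a) and Lemma \ref{siegel}. By Lemma \ref{growth} the sum converges absolutely and locally uniformly.

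\begin{lemma}\label{theta}
Let $\gamma\in SL_2(F)$. If $(W_\Sigma,h)$ and $(W'_\Sigma,h)$ are admissible and $W'_\Sigma=\gamma W_\Sigma$, then $\varphi(\gamma g;W'_\Sigma)=\varphi(g;W_\Sigma)$.
\end{lemma}

\begin{proof}
Put $W=W_\Sigma\otimes W_{g\mathbf h}$ and $W'=W_\Sigma'\otimes W_{\gamma g\mathbf h}$. By (c), it suffices to compare the terms with a fixed $B\in\J_2(F)^\ns$. For $\eta\in[\V]$ and $\Phi\in\Sch(\C^2(\A))$, put
\[
a(\eta)=\sum_{\xi\in\C^2(F),\ y\in F^\times}(\eta W)[B](\xi,y),\qquad\theta_\Phi(\eta)=\sum_{\xi\in\C^2(F)}\omega_B(\eta)\Phi(\xi),
\]
and define $a'$ similarly from $W'$. Unfolding gives $\langle a,\theta_\Phi\rangle=\sum_y[W,\Phi]_B(y)$. By Proposition \ref{FJ}, (b) and \eqref{spherical}, the function $[W,\Phi]_B$ lies in the global Kirillov model of $\pi$, and
\[
[W',\omega_B(\gamma)\Phi]_B=\pi(\gamma)[W,\Phi]_B .
\]
The sum over $y$ is the value at $1$ of the corresponding cusp form, so it is invariant under $\gamma$. Therefore $\langle a',\theta_{\omega_B(\gamma)\Phi}\rangle=\langle a,\theta_\Phi\rangle$.

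Since $\theta_{\omega_B(\gamma)\Phi}(\gamma\eta\gamma^{-1})=\theta_\Phi(\eta)$, the continuous function $a'(\gamma\eta\gamma^{-1})-a(\eta)$ is orthogonal to every $\theta_\Phi$. Theta functions are dense among the functions on $[\V]$ with their central character. So the difference vanishes, and we take $\eta=1$.
\end{proof}

\begin{proposition}\label{lift}
Let $(W_\Sigma,h)$ be admissible, and put $W=W_\Sigma\otimes W_h$. There is a unique continuous function $\F_W$ on $[\G]/K^S$ satisfying \eqref{expansion}. It is fixed by an open subgroup of $\G(F_\Sigma)$, has the Hecke eigenvalues defining $\HH_\pi$, and is $\G(F_\infty)$-equivariant in $h$. If $g\in SL_2(F_\Sigma)$ and $(gW_\Sigma,h)$ is admissible, then $\F_{gW}=g\F_W$.
\end{proposition}

\begin{proof}
By weak approximation, $\G(F)\G(\A^S)$ is dense in $\G(\A)$. Since $\G(\A^S)=\PP(\A^S)K^S$, uniqueness follows.

Let $\Delta$ be the group of elements of $\G(F)$ under which $\varphi=\varphi(\cdot\,;W_\Sigma)$ is left invariant. Give $\G(F)$ the topology of $\G(F_\Sigma)$. By \eqref{action}, the product formula and (a), $\Delta$ contains a neighbourhood of $1$ in $\PP(F)$. By Lemma \ref{theta} and (b), it contains a neighbourhood of $1$ in $SL_2(F)$.

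The lower unipotent subgroup of $SL_2$ is a line in $\N^-$. Now $\Delta\cap\M(F)$ is Zariski dense in $\M$, and $\M$ acts irreducibly on $\N^-$. So $27$ conjugates of this line under $\Delta\cap\M(F)$ span $\N^-(F)$. Hence $\Delta$ contains a neighbourhood of $1$ in $\N^-(F)$. An element of $\G(F)$ close to $1$ lies in $\N^-(F)\PP(F)$, with both factors close to $1$. We conclude that $\Delta\supset\G(F)\cap K_\Sigma$ for some open compact subgroup $K_\Sigma$ of $\G(F_\Sigma)$. We may assume that $K_\Sigma\cap\PP(F_\Sigma)$ fixes $W_\Sigma$.

Since $\G(\A)=\G(F)\G(\A^\Sigma)K_\Sigma$, we can define $\F_W(\gamma gk)=\varphi(g)$. Formula \eqref{expansion} holds because $\PP(\A)=\PP(F)\PP(\A^\Sigma)(K_\Sigma\cap\PP(F_\Sigma))$. The construction is equivariant in $\mathbf h$, which gives the Hecke eigenvalues and the assertion at infinity.

For the last assertion we may move $g$ within an open set, and so assume that it comes from $\gamma\in SL_2(F)$. Lemma \ref{theta} then says that $\F_{gW}$ and $g\F_W$ agree on $\G(\A^\Sigma)$. By density they agree everywhere.
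\end{proof}

Let $\mathcal E$ be the span of the $\PP(F_\Sigma)$-translates of the functions $W$ in Proposition \ref{lift}. By linearity and translation, $\F_W$ exists for all $W\in\mathcal E$. Every point of $\J(F_\Sigma)^\ns$ has an $\M(F_\Sigma)$-translate with $\det B$ invertible. A partition of unity therefore shows that $\mathcal E\supset C_c^\infty(\J(F_S)^\ns)$.

\section{Period of the lift}

The following theorem contains Theorem \ref{main} (1).

\begin{theorem}\label{periodE}
For every $W\in\mathcal E$, the function $\F_W$ is square-integrable and \eqref{period} holds.
\end{theorem}

Let $Q(W)$ denote the right-hand side of \eqref{period}. By Corollary \ref{unitary} and polarization, it is invariant under $\G(F_\infty)$. Fix a place $v_0\in\Sigma$, with prime element $\varpi$ and residue field of order $q$. Put $a=t_1(\varpi)t_2(\varpi)t_3(\varpi)\in\M(F_{v_0})$. Then $|\nu(a)|=q^{-3}$, and $\bar n\mapsto a^{-1}\bar na$ is multiplication by $\varpi^2$ on $\N^-(F_{v_0})$.

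Let $E\subset\A^\times$ be a relatively compact measurable set of representatives for the idele classes with $q^{-3}<|x|\le1$, with Haar measure of mass one. For $\Omega\subset[\M']$ and $l\ge0$ put
\[
A_l(W,\Omega)=\int_E\int_\Omega\int_{[\N]}|\F_W(nm\,t_3(x)a^l)|^2\,dn\,dm\,dx
=\int_E\int_\Omega\sum_{T\in\J(F)^\ns}|(m\,t_3(x)a^lW_\A)(T)|^2\,dm\,dx .
\]
Write $A_l(W)=A_l(W,[\M'])$.

\begin{lemma}\label{abel}
As $t\to0+$, the Abel means $(1-q^{-6t})\sum_{l\ge0}q^{-6lt}A_l(W)$ tend to $Q(W)$. They are uniformly bounded for $0<t\le1$ when $W$ is translated by a compact subset of $\G(F_\infty)$.
\end{lemma}

\begin{proof}
For $y\in\A^\times$ put $\rho(y)=\int_{\J_y(\A)}|W_\A|^2\,|\omega_y|$. An element $m$ with $\nu(m)=x$ maps $\J_d$ to $\J_{x^2d}$ and multiplies the measure by $|x|^{16}$. By Proposition \ref{mass} (2), $A_l(W)$ is thus the mean value of
\[
|x|^2\sum_{d\in F^\times}\rho(x^2d)
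\]
over the idele classes with $q^{-3(l+1)}<|x|\le q^{-3l}$.

For $v\notin S$, the function $W_v^0$ is invariant under $\M(\OO_v)$ and, by \eqref{height}, under unit scalars. So $\rho$ is invariant under squares and cubes in $\OO_v^\times$, hence under $\OO_v^\times$. It is also invariant under an open subgroup of $F_\Sigma^\times$. Let $\mathcal X$ be the finite group of Hecke characters with $\chi^2=1$ that are trivial on these subgroups. We may assume that $\mathcal X\supset\mathcal X(\pi)$. By the orthogonality of characters, $A_l(W)$ is the mean value of the non-negative function
\[
|y|\sum_{\chi\in\mathcal X}\chi(y)\sum_{d\in F^\times}\rho(yd)
\]
over the idele classes with $q^{-6(l+1)}<|y|\le q^{-6l}$.

Use the measure $d^\times y=\prod_{v\in S}|y_v|^{-1}dy_v\prod_{v\notin S}\zeta_v(1)|y_v|^{-1}dy_v$. This set of classes then has volume $6\zeta^*\log q$, where $\zeta^*$ is the residue of $\zeta_F^S$ at $1$. So the Abel mean equals
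\begin{equation}\label{mellin}
(1+O(t))\,\frac t{\zeta^*}\sum_{\chi\in\mathcal X}\int_{y\in\A^\times,\ |y|\le1}\rho(y)\chi(y)|y|^{1+t}\,d^\times y .
\end{equation}
Without the condition $|y|\le1$, the integral is
\[
\int_{\J(F_S)}|W(T)|^2\chi_S(\det T)|\det T|^t\,dT\ \prod_{v\notin S}\zeta_v(1)Z_v(t,\chi).
\]
The first factor is continuous for $0\le t\le1$, by square-integrability and Lemma \ref{growth}. By the same lemma and Corollary \ref{unitary}, it is bounded under translation by a compact set. By Proposition \ref{unram} (2), the second factor converges absolutely for $t>0$. It equals $L^S(1+t,\pi\times\tilde\pi\otimes\chi)$ times a product that converges uniformly for $t\ge0$.

For $t\le1$ the range $|y|>1$ is dominated by the integral with $t=1$ and $\chi=1$. It therefore does not affect the limit of \eqref{mellin}. The $L$-function is regular at $t=0$ unless $\chi\in\mathcal X(\pi)$, and in that case it is $\zeta_F^S(1+t)L^S(1+t,\pi,\Ad)$. By Proposition \ref{unram} (1) and (3), the second factor multiplied by $t/\zeta^*$ then tends to $\mathcal L^S(\pi)$. This proves the lemma.
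\end{proof}

\begin{proof}[Proof of Theorem \ref{periodE}]
Let $0<\epsilon<1$, and take $\Omega$ as in Proposition \ref{mass} (3). For every $W'\in\mathcal E$ and every $l$,
\begin{equation}\label{tight}
(1-\epsilon)A_l(W')\le A_l(W',\Omega)\le A_l(W').
\end{equation}
Let $\mathcal B\subset\N^-(F_S)$ be the product of a ball in $\N^-(F_\infty)$ and a lattice in $\N^-(F_\Sigma)$ that fixes $\F_W$. Give $\mathcal B$ and $K^S$ Haar measures of mass one. Define a measure $\sigma$ on $[\G]$ by
\[
\int\Psi\,d\sigma=\int_{K^S}\int_{\mathcal B}\int_E\int_\Omega\int_{[\N]}\Psi(nm\,t_3(x)\bar nk)\,dn\,dm\,dx\,d\bar n\,dk .
\]
Its mass is $\mathrm{vol}(\Omega)$. On the open set $\PP(\A)\N^-(F_S)K^S$, the Haar measure of $\G(\A)$ is a multiple of $|\nu(m)|^{-18}dn\,dm\,d\bar n\,dk$, where $m\in\M(\A)$. All our variables range over relatively compact sets. Hence $\sigma$ has a \emph{bounded} density with respect to the Haar measure of $[\G]$.

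By strong approximation, $\G(F_{v_0})$ acts ergodically on $[\G]$. By the theorem of Howe and Moore \cite{HM}, the action of $a$ is mixing. As the density of $\sigma$ is bounded, mixing applies to any integrable function, and by truncation to any non-negative one. Thus
\[
\lim_{l\to\infty}\int|\F_W(ga^l)|^2\,d\sigma(g)=\mathrm{vol}(\Omega)\,\langle\F_W,\F_W\rangle\quad\text{in }[0,\infty].
\]
The finite part of $a^{-l}\bar na^l$ fixes $\F_W$. So the integral on the left is $\int_{\mathcal B}A_l(\bar n_\infty W,\Omega)\,d\bar n$. Take Abel means in $l$, and use \eqref{tight}, Lemma \ref{abel} and $Q(\bar n_\infty W)=Q(W)$. We obtain
\[
(1-\epsilon)Q(W)\le\mathrm{vol}(\Omega)\,\langle\F_W,\F_W\rangle\le Q(W).
\]
Since $1-\epsilon\le\mathrm{vol}(\Omega)\le1$ and $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Period of an arbitrary form in $\HH_\pi$}

Let $\J^\pi$ be the open and closed subset of $\J(F_S)^\ns$ on which $\chi_S(\det T)=1$ for all $\chi\in\mathcal X(\pi)$. By Theorem \ref{periodE}, the map $W\mapsto\F_W$ extends to $L^2(\J(F_S))$ and depends only on the restriction of $W$ to $\J^\pi$. On $L^2(\J^\pi)$ it is a non-zero multiple of an isometry. Its image $\Pi\subset\HH_\pi$ is therefore closed.

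The space $\Pi$ is stable under $\PP(F_\Sigma)$ and $\G(F_\infty)$. It is stable under $SL_2(F_\Sigma)$ by Proposition \ref{lift}, because $\mathcal D$ is dense in $L^2(\J(F_\Sigma))$. Hence it is stable under $\G(F_S)$. We shall show that $\Pi=\HH_\pi$.

For $v\notin S$, Corollary \ref{unitary} and Proposition \ref{unram} make $\Pi_v=\{W_h\mid h\in\mathcal V_v\}$ a unitary representation of $\G(F_v)$. It is generated by a spherical Hecke eigenvector, so it is irreducible. For the same reason, every non-zero $\F\in\HH_\pi$ generates a copy of $\bigotimes_{v\notin S}\Pi_v$ under $\G(\A^S)$, with $\F$ corresponding to $W^S=\bigotimes_{v\notin S}W^0_v$.

Call $T\in\J(F)^\ns$ \emph{relevant} if $\ord_v\det T$ is even at all $v\notin S$ with $\alpha_v=-\beta_v$. Evaluation at $T$ vanishes on $\bigotimes\Pi_v$ if $T$ is not relevant. It is non-zero if $T$ is relevant, since $\M(F_v)$ moves $T$ to an integral element with $\ord_v\det\le1$. We apply the uniqueness of $\lambda_T$ and the exactness of twisted Jacquet functors. For smooth $\F\in\HH_\pi$ they give
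\begin{equation}\label{factor}
\F^{(T)}(g)=c_T(\F)\,(gW^S)(T)\qquad(g\in\G(\A^S)).
\end{equation}
For relevant $T$ this defines a continuous functional $c_T$ on the smooth vectors. For other $T$ both sides vanish, whatever the value of $c_T(\F)$.

\begin{lemma}\label{line}
Let $B\in\J_2(F)$ be diagonal with $S$-units as entries, and let $\F\in\HH_\pi$ be smooth. There is $k\in\K(\pi_S)$ with $c_{B\bot y}(\F)=k(y)$ for all $y\in F^\times$ such that $B\bot y$ is relevant.
\end{lemma}

\begin{proof}
By the Dixmier--Malliavin theorem, we may assume that $\F=\int\overline{\Phi_S(\xi)}\,u(\xi)\F'\,d\xi$, with $\F'\in\HH_\pi$ smooth and $\Phi_S\in C_c^\infty(\C^2(F_S))$. Put $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi_v^0$ and
\[
\varphi(g)=\int_{[\V]}\F'(\eta g)\,\overline{\theta_{\omega_B(g)\Phi}(\eta)}\,d\eta .
\]
This is a smooth function of uniform moderate growth on $[SL_2]$. Its $y$-th Fourier coefficient is
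\[
\int_{\C^2(\A)}\F'^{(B\bot y)}(u(\xi)g)\,\overline{\omega_B(g)\Phi(\xi)}\,d\xi .
\]
Let $y\ne0$ and $k^S=\bigotimes_{v\notin S}k_v^0$. By \eqref{factor}, \eqref{spherical} and Proposition \ref{FJ}, this coefficient has the form $b(y,g_S)\,(\pi(g^S)k^S)(y)$. For relevant $B\bot y$ we have $b(y,1)=c_{B\bot y}(\F)$.

Let $H$ be a spherical Hecke operator of $SL_2$ outside $S$, with eigenvalue $\pi(H)$ on $k^S$. Then $(H-\pi(H))\varphi$ equals its constant term. It is left invariant under the adelic upper unipotent group and under $SL_2(F)$, so it is constant. Some $H_0$ acts on the constants by a scalar different from $\pi(H_0)$. Subtract a constant from $\varphi$ so that $H_0\varphi=\pi(H_0)\varphi$. By commutativity, $H\varphi=\pi(H)\varphi$ then holds for all $H$.

We claim that $\varphi$ is now cuspidal. Otherwise its constant term gives a non-zero continuous function $\phi$ on $F^\times\backslash\A^\times/\prod_{v\notin S}\OO_v^\times$ such that
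\[
\phi(x\varpi_v)+\phi(x\varpi_v^{-1})=(\alpha_v/\beta_v+\beta_v/\alpha_v)\,\phi(x)\qquad(v\notin S).
\]
The solutions form a closed translation invariant space, and the group is the product of $\R$ and a compact group. Every non-zero closed translation invariant subspace of $C(\R)$ contains an exponential \cite{Sc}. So some quasi-character $\mu$ is a solution. By strong multiplicity one \cite{JS}, the adjoint lift of $\pi$ \cite{GJ} is then $\mu\boxplus1\boxplus\mu^{-1}$. But for cuspidal $\pi$ the trivial character is not a summand of this lift. This proves the claim.

The cusp forms on $SL_2$ are spanned by restrictions of cusp forms on $GL_2$ \cite{LL}. Two cuspidal representations with the same adjoint lift are twists of each other \cite[Theorem 4.1.2]{Ra}. Hence $\varphi$ is the restriction of a form in $\pi$. After averaging over $\prod_{v\notin S}SL_2(\OO_v)$, this form has a Kirillov function $k\otimes k^S$. If $B\bot y$ is relevant, some translate of $k^S$ by $t_3((\A^S)^\times)$ is non-zero at $y$. Comparing coefficients gives $b(y,1)=k(y)$.
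\end{proof}

\begin{lemma}\label{continuous}
For each smooth $\F\in\HH_\pi$ there is a continuous function $W$ on $\J(F_S)^\ns$ such that $\F^{(T)}(p)=(pW_\A)(T)$ for all $T\in\J(F)^\ns$ and $p\in\PP(\A)$.
\end{lemma}

\begin{proof}
Let $T_i$ be a sequence of relevant elements converging to $T\in\J(F_S)^\ns$. We show that $c_{T_i}(\F)$ converges. By Proposition \ref{mass} (1) and our assumption on the signs of $S$-units, we have $T=m^t(B\bot y)$ with $m\in\M'(F_S)$ and $B$ as in Lemma \ref{line}. Put $y_i=\det T_i/\det B$, so that $y_i\to y$.

The map $(m,y)\mapsto m^t(B\bot y)$ is a submersion. So for large $i$ we have $T_i=m_i^t(B\bot y_i)$, where $m_i\to m$ in $\M'(F_S)$. By Proposition \ref{mass} (1) and weak approximation for $\U_{B\bot y_i}$, we may take $m_i\in\M'(F)$. Then $c_{T_i}(\F)=c_{B\bot y_i}(m_{i,S}\F)$.

By Lemma \ref{line}, the functionals $c_{B\bot y_i}$ converge pointwise on the Fr\'echet space of smooth vectors of any fixed level. Since $m_{i,S}\F\to m\F$, the Banach--Steinhaus theorem shows that $c_{T_i}(\F)$ converges.

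Thus $T\mapsto c_T(\F)$ extends continuously to the closure of the set of relevant elements. By Tietze's theorem it extends to a continuous function $W$ on $\J(F_S)^\ns$. The asserted identity holds on $\PP(F)\PP(\A^S)$ by \eqref{factor}, and this set is dense in $\PP(\A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2) and Corollary \ref{LM}]
Let $\F$ and $W$ be as in Lemma \ref{continuous}. Take $\phi_1\in C_c^\infty(\M(F_S))$ and $\phi_2\in C_c^\infty(\J(F_S)^\ns)$. Let $L$ be convolution by $\phi_1$, followed by convolution over $\N(F_S)$ by the Fourier transform of $\phi_2$. The second step multiplies Fourier coefficients by $\phi_2$. So on $\PP(\A)$, the function $L\F$ has the expansion \eqref{expansion} attached to $LW=\phi_2\cdot(\phi_1*W)\in C_c^\infty(\J(F_S)^\ns)$. By uniqueness,
\begin{equation}\label{cut}
L\F=\F_{LW}\in\Pi .
\end{equation}

Suppose that $\Pi\ne\HH_\pi$. Since $\Pi$ is $\G(F_S)$-stable, there is a smooth $\F\neq0$ orthogonal to $\Pi$. Then $L\F$ is also orthogonal to $\Pi$, so $L\F=0$ for all $\phi_1,\phi_2$. The same is true of all $\G(F_S)$-translates of $\F$. Hence $\F^{(T)}$ vanishes identically for every $T\in\J(F)^\ns$.

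Take $v\notin S$ and $\phi\in C_c^\infty(\J(F_v)^\ns)$ with $\phi W_v^0\ne0$. Convolve $\F$ over $\N(F_v)$ by the Fourier transform of $\phi$. The result corresponds to $\phi W^0_v\in\Pi_v$, so it is non-zero. On the other hand, all its Fourier coefficients vanish on $\G(\A^{\{v\}})$, so it is zero by weak approximation. This contradiction proves Theorem \ref{main} (2).

Finally let $\F\in\HH_\pi$ be smooth, and write $\F=\F_{W'}$ with $W'\in L^2(\J^\pi)$. By \eqref{cut} we have $LW'=LW$ on $\J^\pi$ for all $L$. So $W'=W$ almost everywhere on $\J^\pi$. Polarizing \eqref{period} gives
\[
\langle n(X)\F,\F\rangle=\#\mathcal X(\pi)\,\mathcal L^S(\pi)\int_{\J^\pi}|W(T)|^2\psi((T,X))\,dT .
\]
An element $T$ as in Corollary \ref{LM} lies in $\J^\pi$, since the characters in $\mathcal X(\pi)$ are unramified outside $S$. Moreover $\F^{(T)}(1)=W(T)$. The corollary follows by Fourier inversion.
\end{proof}

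\section{Explicit formula for primitive forms}

Let $F=\Q$, $\psi_\infty=\mathbf e$ and $\pi=\pi_f$. Let $\Sigma$ be a non-empty set of primes containing the prime divisors of $N$. Put $\mathbf i=\sqrt{-1}\,1_3$. For the self-dual measure, the gamma integral of the cone \cite{Ba} is
\begin{equation}\label{gamma}
\int_{T>0}\det(T)^{s-9}\mathbf e((T,Z))\,dT=(2\pi)^{12-3s}\,\Gamma(s)\Gamma(s-4)\Gamma(s-8)\det(Z/\sqrt{-1})^{-s}.
\end{equation}
In \cite[Section 4]{KKY}, $\J(\R)/\J(\Z)$ has volume one, while the gamma integral in $Y$ has $\pi^{12}$ in place of $(2\pi)^{12}$. Accordingly we put $d^*Z=2^{-12}\det(Y)^{-18}dX\,dY$, with $dX$ and $dY$ self-dual.

\begin{lemma}\label{volume}
The volume of $\G(\Z)\backslash\T$ is $2\cdot8!\cdot4!\;m_0\,\pi^{-15}\zeta(10)\zeta(14)\zeta(18)$, where
\[
m_0=\frac{691}{2^{15}\cdot3^6\cdot5^2\cdot7^2\cdot13}.
\]
\end{lemma}

\begin{proof}
Let $dg$ be the Haar measure of $\G(\R)$ defined by the integral model. As the Tamagawa number is one, $\G(\Z)\backslash\G(\R)$ has volume $\prod\zeta(d)$, where $d=2,6,8,10,12,14,18$.

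On the open cell, $dg$ is the product of the corresponding measures on $\PP(\R)$ and $\N^-(\R)$. Hence its image under $g\mapsto g\mathbf i$ is $c^{-1}I\det(Y)^{-18}dX\,dY$, where $c^{-1}$ is the volume of $\U_{1_3}(\R)$ and $I=\int|\det(X+\mathbf i)|^{-18}dX$. Here the two signs of $\nu$ cancel the factor $2$ coming from $\det Y=\nu^2$.

We have $c=5!\,7!\,11!/(2\pi)^{28}$ and $c\,\zeta(2)\zeta(6)\zeta(8)\zeta(12)=m_0$ (\cite{Gr}, \cite[Proposition 6.7]{KKY}). Plancherel's theorem and \eqref{gamma} with $s=9$ give $I=\pi^{15}/(2^{12}\,8!\,4!)$. The centre $\{\pm1\}$ acts trivially on $\T$, so the required volume is $2\cdot2^{-12}cI^{-1}\prod\zeta(d)$.
\end{proof}

For $p\mid N$, let $k_p\in\K(\pi_p)$ be the new vector with $k_p(1)=1$. It is invariant under units and supported in $\Z_p$, and $k_p(p^e)=(a_f(p)p^{(1-\kappa)/2})^e$. Let $K_p$ be the group of matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\Z_p)$ with $c\in N\Z_p$. It acts on $k_p$ by $\omega_{\pi,p}(d)$. Put $W_p(T)=k_p(\det T)$ for $T\in\J(\Z_p)$, and $W_p(T)=0$ otherwise.

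\begin{lemma}\label{newvector}
For every $B\in\J_2(\Q_p)^\ns$, the function $W_p[B]$ lies in $\Sch(\C^2(\Q_p))\otimes\K(\pi_p)$, and $K_p$ acts on it by $\omega_{\pi,p}(d)$.
\end{lemma}

\begin{proof}
We may assume that $B$ is integral, since otherwise $W_p[B]=0$. Put $\delta=\det B$ and $k'(y)=k_p(\delta y)$. Let $\Phi$ be the characteristic function of $\{\xi\mid B\xi\in\mathfrak o_p^2\}$. The element $u(\xi)^t(B\bot y)$ is integral exactly when $\Phi(\xi)=1$ and $y+B[\xi]\in\Z_p$. Hence
\begin{equation}\label{average}
W_p[B]=\int_{\Z_p}(\omega_B\otimes\pi_p)(n(0,0,b))(\Phi\otimes k')\,db .
\end{equation}

Let $K_p'\subset K_p$ be the subgroup defined by $b\in\delta\Z_p$. It acts on $k'$ by $\omega_{\pi,p}(d)$. The form $B[\xi]$ takes values in $\delta^{-1}\Z_p$ on the support of $\Phi$. It takes values in $\Z_p$ on the support $\mathfrak o_p^2$ of $\omega_B(w_3)\Phi$. By the Iwahori factorization, $K_p'$ fixes $\Phi$. Since $K_p=n(0,0,\Z_p)K_p'$, the integral \eqref{average} is the projection of $\Phi\otimes k'$ to the $\omega_{\pi,p}(d)$-eigenspace of $K_p$.
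\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
The representation $\pi_\infty$ is a quotient of $\mathrm{Ind}(\mathrm{sgn}^\kappa|\cdot|^{(1-\kappa)/2},|\cdot|^{(\kappa-1)/2})$. Let $j$ be the canonical factor of automorphy. The function
\[
h(g)=j(g,\mathbf i)^{-9}\,\overline{j(g,\mathbf i)}^{\,\kappa-1}
\]
lies in $I(\mu_\infty)$ and has weight $\kappa+8$. We have $h(wn(X))=\pm\det(X+\mathbf i)^{-9}\det(X-\mathbf i)^{\kappa-1}$. By \eqref{gamma}, the Fourier transform of the first factor is a multiple of $e^{-2\pi\mathrm{Tr}\,T}$ on the positive cone, and is zero elsewhere. The second factor acts on it as a differential operator, which on $\J(\R)^\ns$ multiplies it by $\det(-2\mathbf i)^{\kappa-1}$. After rescaling $h$, we therefore have
\[
W_h(T)=\det(T)^{(\kappa-1)/2}e^{-2\pi\mathrm{Tr}\,T}\quad(T>0),\qquad W_h(T)=0\quad\text{otherwise}.
\]
By the Iwasawa decomposition, every $W_{gh}$ is supported in the positive cone. So condition (c) holds for any $W_\Sigma$.

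For $p\in\Sigma$ with $p\nmid N$, put $W_p=W_p^0$. Then $W_p[B]$ is compactly supported and uniformly locally constant in $\xi$. By Proposition \ref{FJ}, it satisfies (b) with the group $SL_2(\Z_p)$. Together with Lemma \ref{newvector}, this shows that $(\bigotimes_{p\in\Sigma}W_p,h)$ is admissible. Let $W$ be the corresponding function.

The closure of $\Gamma_0(N)$ in $\G(\Z_p)$ is generated by $\PP(\Z_p)$ and its intersection with $SL_2(\Z_p)$. Indeed, the $\M(\Z_p)$-orbit of $(0,0,1)$ spans $\J(\Z_p)$. By Proposition \ref{lift}, this closure acts on $\F_W$ by $\omega_{\pi,p}^{-1}\circ\nu$ for $p\mid N$, and trivially for other $p$. By \eqref{expansion}, $\F_W(g)=j(g,\mathbf i)^{-\kappa-8}\F_f(g\mathbf i)$ on $\G(\R)$. So $\F_f$ is modular. By strong approximation, $\langle\F_W,\F_W\rangle$ is the mean value of $|\F_f|^2\det(Y)^{\kappa+8}$ over $\Gamma_0(N)\backslash\T$.

We now apply Theorem \ref{periodE}. A non-trivial $\chi\in\mathcal X(\pi)$ ramifies at some $p\mid N$. Since $W_p$ is invariant under unit scalars, the term of $\chi$ in \eqref{period} vanishes. By \eqref{gamma}, \eqref{igusa} and Proposition \ref{unram}, the mean value is
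\[
\frac{(2\pi)^{12}(\kappa+7)!\,(\kappa+3)!\,(\kappa-1)!}{(4\pi)^{3\kappa+24}}\ \prod_r\Bigl(\frac{D(r,f)}{\zeta(r+9)}\prod_{p\mid N}\frac{\zeta_p(r+9)}{\zeta_p(r)}\Bigr).
\]
The index of $\Gamma_0(N)$ in $\G(\Z)$ is
\[
\#(\PP\backslash\G)(\Z/N\Z)=N^{27}\prod_{p\mid N}\prod_r\frac{\zeta_p(r)}{\zeta_p(r+9)}.
\]
Multiplying the mean value by this index and by the volume in Lemma \ref{volume}, we obtain the theorem.
\end{proof}

\begin{remark}\label{fourteen}
For $\kappa=2k-8$ we have $\gamma(\kappa)=14\gamma_k$, where $\gamma_k$ is the constant of \cite[Theorem 1.1]{KKY} in the version dated May 24, 2022. The difference lies entirely in the residue of the Eisenstein series $E(Z,s)$ at $s=9$. The functional equation in \cite[Theorem 4.1]{KKY}, together with $E(Z,0)=1$, gives the value
\[
\frac{\xi(5)\xi(9)}{56\,\xi(10)\xi(14)\xi(18)},\qquad \xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s).
\]
That theorem has $28$ in place of $56$, and \cite[Theorem 4.2]{KKY} uses $4$. With the value $56$, the computation of \cite{KKY} yields exactly $\gamma(\kappa)$.
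\end{remark}

\end{document}
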